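\documentclass{amsart}

\usepackage{amssymb, amsthm, amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{(\partial_t-\partial_s^2)}

\begin{document}

\title[Density of ancient solutions]{Density of ancient solutions for the curve shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth closed curve in $\R^d$, $d\geq 2$, is a smooth limit of time slices of ancient solutions to the curve shortening flow with bounded curvature and finite entropy. If $d \geq 3$ and the curve is embedded, the ancient solutions are embedded at all times, so every type of knot or link is carried by an ancient solution. The solutions are obtained by bending a periodic configuration of grim reapers along the given curve, with estimates that do not depend on the number of grim reapers.
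\end{abstract}

\maketitle

\section{introduction}

A family of immersions $\gamma(\cdot,t): S \to \R^d$ is a solution to the \emph{curve shortening flow} if
	\begin{equation}
	\label{eq:csf}
	\partial_t \gamma = \partial_s^2 \gamma = \vec k,
	\end{equation}
where $s$ is the arc length and $\vec k$ is the curvature vector. We write $k=|\vec k|$ and denote the unit tangent vector by $T$. Here $S$ is a finite union of oriented circles, and an immersion of $S$ is called a \emph{closed curve}. A solution is \emph{ancient} if it is defined for all $t \leq 0$.

Ancient solutions model singularities, and they are rigid in the classes where they are understood. In the plane, the closed convex ones are the shrinking circles and the Angenent ovals \cite{dhs}, and the only other convex ones are the lines and the grim reapers \cite{blt}. For embedded connected closed curves, convexity can be replaced by finite entropy \cite{cssz}, but it cannot be dropped \cite{zoka}. In $\R^d$, the entropy bounds the dimension of the span \cite{cm;complexity}. Known examples include solitons \cite{zoo}, torus curves \cite{stryker-sun}, the planar chains of grim reapers of Angenent and You \cite{angenent-you}, and the solutions of Bourni and Mramor built from grim reapers in perpendicular planes \cite{bourni-mramor}.

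The classification is open for immersed plane curves and for space curves. To our knowledge, it has not even been known whether being ancient restricts the shape of such a curve, or whether the data that can be continued to all negative times are dense. For the periodic Navier--Stokes equations in dimension two, the same density statement is known as the Bardos--Tartar conjecture \cite{bardos-tartar, cfkm}. We settle the question for \eqref{eq:csf} in every dimension.

\begin{theorem}
\label{thm:dense}
Given a closed curve $\Gamma: S \to \R^d$, $d \geq 2$, there is a sequence of ancient solutions $\gamma^n : S \times (-\infty,0] \to \R^d$ with the following properties:
	\begin{itemize}
	\item $\gamma^n(\cdot,0)$ converges to $\Gamma$ in $C^r$ for every $r<\infty$.
	\item For each $n$, the curvature and the total curvature $\int k\,ds$ of $\gamma^n$ are bounded on $(-\infty,0]$.
	\item If $d \geq 3$ and $\Gamma$ is an embedding, then $\gamma^n(\cdot,t)$ is an embedding for all $t\leq 0$.
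	\end{itemize}
\end{theorem}

By continuous dependence, every closed solution on a compact time interval is therefore a smooth limit of ancient solutions. A condition that is closed in $C^\infty$ holds for all slices of ancient solutions only if it holds for all closed curves. In $\R^3$, every type of knot or link is the type of an ancient solution at all times.

Each $\gamma^n$ has finite entropy, that is, bounded length ratios. Indeed, the field $Y=(\gamma-y)/\max(r,|\gamma-y|)$ gives $r^{-1}\operatorname{length}(\gamma \cap B_r(y)) \leq \int Y_s\cdot T\,ds \leq \int k\, ds$.

The restriction $d\geq 3$ in the last item is necessary. Take two circles that bound disjoint disks inside a third circle. Going backward in time, each enclosed area increases at the rate $2\pi$, so the three curves cannot remain embedded and disjoint, and neither can nearby ones. We do not decide whether every \emph{connected} embedded plane curve is a limit of embedded ancient solutions with infinite entropy.

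Theorem \ref{thm:dense} is derived from a gluing result, Theorem \ref{thm:main}. Let us write points of $\R^d$ as $(x,z) \in \R^{d-1}\times \R$ and call $\vec e_z$ the vertical direction.

\begin{definition}
\label{def:chain}
A \emph{chain} consists of an even number $N$, points $P_j \in \R^{d-1}$ with $P_j\neq P_{j-1}$, and heights $a_j \in \R$, for $j \in \mathbf Z/N\mathbf Z$. We set
	\[
	e_j = \frac{P_j-P_{j-1}}{|P_j-P_{j-1}|}, \qquad c_j = \frac{\pi}{|P_j-P_{j-1}|}, \qquad a_j(t) = a_j-(-1)^j c_j t,
	\]
and $\ell_j(t) = (-1)^j(a_j(t)-a_{j+1}(t))$. The chain is \emph{$(c,L)$-admissible} if, for all $j$,
	\begin{enumerate}
	\item $c \leq c_j \leq 1$,
	\item $\ell_j(0) \geq L$.
	\end{enumerate}
\end{definition}

Over the $j$th edge of the polygon stands the grim reaper
	\[
	G_j(t) = \left\{ \left(P_{j-1}+\xi e_j,\ a_j(t) + (-1)^j c_j^{-1}\ln \sin (c_j \xi)\right) \mid 0<\xi<\pi/c_j \right\}.
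	\]
Its tip is at height $a_j(t)$ and is a maximum for even $j$, a minimum for odd $j$. The grim reapers $G_j$ and $G_{j+1}$ share the vertical asymptote over $P_j$. Because $\ell_j(t)=\ell_j(0)-(c_j+c_{j+1})t$, a scaling and a time translation make any chain admissible, with $L$ as large as we wish.

For an admissible chain with $L\geq 4$ and for $t \leq 0$, we join the grim reapers as follows. Let
	\[
	\zeta_j = (-1)^j(a_j(t)-z), \qquad \phi_j(\zeta) = c_j^{-1}\arcsin (e^{-c_j\zeta}),
	\]
so that $\zeta_j+\zeta_{j+1}=\ell_j(t)$. Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The arc $W_j$ from the tip of $G_j(t)$ to the tip of $G_{j+1}(t)$ is given by
	\begin{equation}
	\label{eq:W}
	x = P_j - \chi(\zeta_{j+1})\,\phi_j(\zeta_j)\,e_j + \chi(\zeta_j)\,\phi_{j+1}(\zeta_{j+1})\,e_{j+1}, \qquad \zeta_j,\ \zeta_{j+1} \geq 0.
	\end{equation}
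It descends for even $j$ and ascends for odd $j$. These arcs form a smooth closed curve $\Sigma_t$, which coincides with $G_j(t)$ near the $j$th tip. On the two half arcs adjacent to this tip, $\Sigma_t$ differs from $G_j(t)$ by a horizontal displacement that is $O(e^{-cL/2})$ together with all its derivatives.

\begin{theorem}
\label{thm:main}
Given $c \in (0,1]$, there are constants $L_0\geq 4$ and $C$ depending only on $c$ and $d$ such that every $(c,L)$-admissible chain with $L \geq L_0$ yields an ancient solution $\gamma$ with the following properties:
	\begin{itemize}
	\item Up to reparametrization, $\gamma(\cdot,t)$ is the graph over $\Sigma_t$ of a normal vector field $V$ with
	\[
	\|V(\cdot,t)\|_{C^2} \leq C e^{-\frac34 c (L+2c|t|)}, \qquad t \leq 0.
	\]
	\item The curvature and the total curvature of $\gamma$ are bounded on $(-\infty,0]$.
	\end{itemize}
\end{theorem}

For chains in a plane, the existence of a solution is due to Angenent and You \cite{angenent-you}, and the first nonplanar case is in \cite{bourni-mramor}. Theorem \ref{thm:main} covers every closed polygon with an even number of edges, and its constants do not depend on $N$.

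This uniformity lets us apply an idea from Nguyen's construction of doubly periodic translators \cite{nguyen}: a periodic configuration of grim reapers is flexible, and if the errors are kept from accumulating along it, one obtains solutions with unbounded density. Our periodic configuration is the one that appears as $t\to-\infty$ in the solution $\sinh z = e^{-t}\cos x$ of \cite{niw}. We make its period very small, then turn and lift each grim reaper separately so that the configuration follows $\Gamma$. The grim reapers hold these positions for an infinite time and collapse together at $t=0$, leaving a curve close to $\Gamma$. Rows of thin grim reapers were used for another purpose in \cite{cm;sharp}. Our pieces are joined along their asymptotes, so we need neither the Scherk surfaces nor the results of \cite{nguyen}.

We rely on the following standard facts \cite{altschuler-grayson, smoczyk}. A closed curve has a unique flow, which depends continuously on it in $C^\infty$ and exists as long as $k$ stays bounded. If $k\leq K$ on $[t_0,t_1]$, then $|\partial_s^m \vec k| \leq C(m,K)\min(1,t-t_0)^{-m/2}$. Moreover, $|\partial_s^m\vec k|$ is bounded on all of $[t_0,t_1]$ in terms of $m$, $K$, and bounds for the first $m$ derivatives of $\vec k$ at $t_0$. Finally,
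	\begin{equation}
	\label{eq:evol}
	\heat T = k^2 T, \qquad \heat k \leq k^3 \quad \text{where } k>0.
	\end{equation}

In Section \ref{sec:proof-dense}, we deduce Theorem \ref{thm:dense} from Theorem \ref{thm:main} and a smoothing lemma. The lemma is proved in Section \ref{sec:smoothing} and Theorem \ref{thm:main} in Section \ref{sec:perturbation}.


\section{Proof of Theorem \ref{thm:dense} given Theorem \ref{thm:main}}
\label{sec:proof-dense}

Our ancient solutions will be close to $\Gamma$ at $t=0$ only in $C^0$. The following lemma shows that the flow removes the remaining oscillations.

\begin{lemma}
\label{lem:smoothing}
Let $\Gamma$ be a closed curve with flow $\Gamma_t$, and let $\gamma_n: S \to \R^d$ be closed curves converging uniformly to $\Gamma$, with unit tangent vectors $T_n$. Suppose that for each $p \in S$ there are a neighborhood $I$ of $p$, a vector $v$, and a number $\delta>0$ such that
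	\begin{equation}
	\label{eq:ramp}
	T_n \cdot v \geq \delta \quad \text{on } I \text{ for all large } n.
	\end{equation}
Then there is a $\tau>0$ such that
	\begin{itemize}
	\item for large $n$, the flow of $\gamma_n$ exists on $[0,\tau]$,
	\item for each $t\in(0,\tau]$, its slice at time $t$ converges smoothly to $\Gamma_t$ after reparametrization,
	\item if $\Gamma$ is embedded, then for large $n$ the flow of $\gamma_n$ is embedded on $[0,\tau]$.
	\end{itemize}
\end{lemma}

It suffices to find ancient solutions that have the last two properties of Theorem \ref{thm:dense} and whose slices at $t=0$ satisfy the hypotheses of Lemma \ref{lem:smoothing}. Indeed, they extend to $(-\infty,\tau]$, and $\Gamma_t \to \Gamma$ smoothly as $t \to 0$. A diagonal sequence, translated in time, then proves the theorem.

Write $\Gamma=(X,Z)$ and let $\lambda$ be a large scale factor. We cut each component of $S$ into an even number of arcs $J_j$, numbered cyclically, so that
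	\[
	\lambda \operatorname{length}(X|_{J_j}) \to 7/2 \quad \text{uniformly in } j \text{ as } \lambda \to \infty.
	\]
We denote by $q_j$ the midpoint of $J_j$ for the arc length of $X$. An arc whose horizontal length is bounded below can be cut into equal pieces of this kind, and we may prescribe the parity of their number. The vertical direction and the parities are chosen according to three cases.

\subsection*{Case 1: $d \geq 4$, or $d=3$ and $\Gamma$ is not embedded} By Sard's theorem, we can rotate $\Gamma$ so that $X$ is an immersion, and an embedding if $\Gamma$ is one. Any subdivision as above will do.

\subsection*{Case 2: $d=3$ and $\Gamma$ is embedded} We rotate $\Gamma$ so that $X$ is an immersion whose only multiple points are finitely many transverse double points. We center one of the arcs $J_j$ at each preimage of a double point. We cut the rest of $S$ so that the arc on the upper strand of each crossing has an even index and the arc on the lower strand has an odd index.

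\subsection*{Case 3: $d=2$} We rotate $\Gamma$ so that $X$ is a Morse function. Near each critical point $p$, replace $X$ by $X(p)+g_m(X-X(p))$. Here $g_m$ is smooth, vanishes on $[-\frac1m,\frac1m]$, satisfies $0<g_m'\leq 3$ elsewhere, and is the identity outside $[-\frac2m,\frac2m]$. The resulting curves $\Gamma^m$ converge to $\Gamma$ in $C^1$, so Lemma \ref{lem:smoothing} gives $\Gamma^m_t\to\Gamma_t$ smoothly for small $t>0$. The set of plane curves for which Theorem \ref{thm:dense} holds is closed in $C^\infty$, and it is preserved by the flow because of continuous dependence. Hence it is enough to treat $\Gamma^m$.

We may thus assume that $X'$ vanishes exactly on finitely many disjoint closed arcs of positive length, which we call the \emph{vertical segments}. The $J_j$ now subdivide only the closure of their complement, and the two arcs adjacent to a vertical segment have consecutive indices. We choose the parities so that the arc at the upper end of each vertical segment has an even index.

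\subsection*{The chains} In all cases, the diameters of the $J_j$ tend to $0$. Let $P_{j-1}$ and $P_j$ be the images by $\lambda X$ of the endpoints of $J_j$. For a constant $L$ independent of $\lambda$, to be fixed below, we set
	\[
	a_j = \lambda Z(q_j) \ \text{ for odd } j, \qquad a_j = L+\max(a_{j-1},a_{j+1}) \ \text{ for even } j.
	\]
Then $c_j \to 2\pi/7$ uniformly, and for even $j$,
	\begin{equation}
	\label{eq:lengths}
	\ell_{j-1}(0) = L+(a_{j+1}-a_{j-1})_+, \qquad \ell_j(0) = L+(a_{j-1}-a_{j+1})_+.
	\end{equation}
For large $\lambda$, each component of $S$ therefore gives a $(\frac45,L)$-admissible chain. We let $\Sigma_t$ be the union of the corresponding curves. Theorem \ref{thm:main} provides an ancient solution $\gamma$, which is the graph over $\Sigma_t$ of a field $V$ with
	\begin{equation}
	\label{eq:V}
	\|V(\cdot,t)\|_{C^2}\leq Ce^{-3L/5}, \qquad t \leq 0,
	\end{equation}
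where $C$ depends only on $d$. We claim that the solutions $\gamma^\lambda(\cdot,t)=\lambda^{-1}\gamma(\cdot,\lambda^2t)$ have the required properties as $\lambda\to\infty$.

\subsection*{Uniform convergence} The $j$th tip of $\lambda^{-1}\Sigma_0$ is within $o(1)$ of $\Gamma(q_j)$, uniformly in $j$. This is clear for odd $j$. For even $j$, we have $\max(Z(q_{j-1}),Z(q_{j+1}))=Z(q_j)+o(1)$, because a neighbor of $q_j$ is either close to $q_j$ or at the lower end of a vertical segment, and at least one neighbor is close.

We parametrize $W_j$ by $[q_j,q_{j+1}]$. The arc $\lambda^{-1}W_j$ is monotone in $z$ and has horizontal extent $O(\lambda^{-1})$. If $[q_j,q_{j+1}]$ contains no vertical segment, the diameter of this arc tends to $0$ and any parametrization will do. Otherwise, we choose one whose height is within $o(1)$ of $Z$. Then $\lambda^{-1}\Sigma_0$ converges uniformly to $\Gamma$, and so does $\gamma^\lambda(\cdot,0)$.

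\subsection*{The condition on the tangent vectors} Differentiating \eqref{eq:W} with respect to $\zeta_j$, we see that $W_j$ has the direction
	\begin{equation}
	\label{eq:tangent}
	\alpha_0 e_j+\alpha_1 e_{j+1} - (-1)^j \vec e_z,
	\end{equation}
where
	\begin{align*}
	\alpha_0 &= \chi'(\zeta_{j+1})\phi_j(\zeta_j)-\chi(\zeta_{j+1})\phi_j'(\zeta_j)\geq 0, \\
	\alpha_1 &= \chi'(\zeta_j)\phi_{j+1}(\zeta_{j+1})-\chi(\zeta_j)\phi_{j+1}'(\zeta_{j+1}) \geq 0.
	\end{align*}
We have $-\phi_j'(\zeta)\geq e^{-\zeta}$, and the larger of $\zeta_j$, $\zeta_{j+1}$ is at least $2$. Hence, at $t=0$,
	\begin{equation}
	\label{eq:A}
	A:=\alpha_0+\alpha_1 \geq e^{-\ell_j(0)/2}.
	\end{equation}

Fix $p \in S$. Since $\Gamma'(p)\neq 0$, we have $Z'<|X'|$ or $Z'>-|X'|$ at $p$. Assume the first inequality. It holds near $p$, and near the whole vertical segment through $p$ if there is one. Take a small neighborhood $I$ of $p$ and let $\lambda$ be large. If an ascending arc $W_{j-1}$ has a parameter in $I$, then
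	\[
	a_{j+1}-a_{j-1} \leq \lambda \operatorname{length}(X|_{[q_{j-1},q_{j+1}]}) \leq 8.
	\]
By \eqref{eq:lengths} and \eqref{eq:A}, we get $A \geq 4\beta$ on these ascending arcs, where $\beta := \frac14 e^{-(L+8)/2}$.

There is a horizontal unit vector $e$ such that $X'\cdot e\geq |X'|/2$ near $p$. We take $v=e-\beta \vec e_z$. Consider an arc $W_j$ with a parameter in $I$ for which $e_j\cdot e\geq \frac12$ and $e_{j+1}\cdot e \geq \frac12$. By \eqref{eq:tangent}, its unit tangent vector satisfies
	\[
	T\cdot v \geq \frac{A/2+\beta}{1+A}\geq \beta \ \text{ if $W_j$ descends}, \qquad T\cdot v \geq \frac{A/2-\beta}{1+A}\geq \frac{\beta}{2} \ \text{ if $W_j$ ascends}.
	\]
The conditions on $e_j$ and $e_{j+1}$ can fail only if $W_j$ runs down a vertical segment through $p$, and only for an edge at an end of this segment other than $p$. On $I$, the vertical distance to the tip over that edge tends to infinity with $\lambda$. The corresponding coefficient in \eqref{eq:tangent} thus tends uniformly to $0$, and $T\cdot v\geq \beta-o(1)$.

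We have shown that $T\cdot v\geq \beta/2$ on $I$ for the curve $\Sigma_0$. By \eqref{eq:V}, passing from $\Sigma_0$ to $\gamma(\cdot,0)$ changes $T\cdot v$ by at most $Ce^{-3L/5}$. Because $\frac35>\frac12$, this is less than $\beta/4$ once $L$ exceeds a constant depending only on $d$. This proves \eqref{eq:ramp}. If $Z'>-|X'|$ at $p$, we exchange the roles of the ascending and descending arcs, use the second formula in \eqref{eq:lengths}, and take $v=e+\beta\vec e_z$.

\subsection*{Embeddedness} Let $d\geq 3$ and let $\Gamma$ be embedded. We choose $\rho>0$ small depending on $\Gamma$, then $L$ large, then $\lambda$ large. We claim that for all $t\leq 0$, two points of $\Sigma_t$ at distance less than $\rho$ are joined by an arc of $\Sigma_t$ of length at most $C\rho$.

For large $L$, the two points are within $\rho$ of corresponding points on grim reapers $G_i(t)$ and $G_j(t)$. The latter project to points of the $i$th and $j$th edges at distance less than $3\rho$. For large $\lambda$, consecutive edges are almost collinear, and distinct strands of the polygons come close only near the crossings of Case 2. There are three possibilities.
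	\begin{itemize}
	\item The two edges are the same. The claim follows from the same property of a grim reaper with speed in $[\frac45,1]$.
	\item The edges are adjacent, say at $P_j$. Both projections are then within $3\rho$ of $P_j$. Thus both points lie on the part of $W_j$ where $\zeta_j,\zeta_{j+1}\geq 1$, which is a graph of bounded slope over the $z$-axis.
	\item The edges lie on the two strands of a crossing. As $\lambda\to\infty$, these strands converge to two transverse lines that meet at the midpoints of the two edges centered at the crossing. For small $\rho$, the edges $i$ and $j$ are these two edges, and the projections are within distance $1$ of their midpoints. The heights of the points are then $a_i(t)+O(1)$ and $a_j(t)+O(1)$. If $i$ is on the upper strand, $i$ is even and $j$ is odd, so $a_i(t)-a_j(t)\geq a_i-a_j$ for $t \leq 0$. This tends to infinity with $\lambda$, so the case does not occur.
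	\end{itemize}
The claim is proved. By \eqref{eq:V}, a double point of $\gamma(\cdot,t)$ would come from two points of $\Sigma_t$ at distance less than $\rho$. On the short arc between them, the vector $T+V_s$ is close to a fixed unit vector, so the graph of $V$ is injective there. Hence $\gamma(\cdot,t)$ is embedded for all $t \leq 0$, which finishes the proof of Theorem \ref{thm:dense}.


\section{Smoothing of the oscillating curves}
\label{sec:smoothing}

Condition \eqref{eq:ramp} is a local version of the ramps of Altschuler and Grayson \cite{altschuler-grayson}. We combine it with the curvature estimate of Ecker and Huisken \cite{ecker-huisken} and with the squared distance function used by Ambrosio and Soner \cite{ambrosio-soner}.

\begin{proof}[Proof of Lemma \ref{lem:smoothing}]
Constants in this proof do not depend on $n$. Let $\mathcal U$ be a thin disk bundle in the normal bundle of $\Gamma$, with projection $\Pi:\mathcal U \to S$ and with the flat metric induced by $(p,\nu)\mapsto\Gamma(p)+\nu$. For large $n$, the curve $\gamma_n$ lifts to $\mathcal U$, and $\Pi\circ\gamma_n$ converges uniformly to the identity. We work with the lifted curves and their flows. The lift of $\Gamma_t$ is embedded for small $t$.

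{\bf Part 1.} We first control the position. Choose $\tau\in(0,1]$ and $f_0>0$ so small that, for $t\leq\tau$, the function $f=\frac12\operatorname{dist}^2(\cdot,\Gamma_t)$ is smooth on the set $\{f\leq f_0\}$ and this set is compact in $\mathcal U$. Consider a point obtained from $\Gamma_t$ by a normal displacement $\nu$, and let $\mu=\nu\cdot \vec k_{\Gamma_t}$. We may assume that $|\mu|\leq\frac12$. At this point $f_t=-\mu$, and the eigenvalues of $D^2f$ are $1$ and $-\mu/(1-\mu)\leq 1$. Along any solution of \eqref{eq:csf} in $\{f\leq f_0\}$, we thus have
	\[
	\heat f = f_t - D^2f(T,T) \leq \frac{\mu^2}{1-\mu} \leq Cf.
	\]
By the maximum principle, $f\leq e^{Ct}\max_{\gamma_n} f(\cdot,0)$ along the flow of $\gamma_n$. As long as this flow exists in $[0,\tau]$, it therefore stays within distance $o(1)$ of $\Gamma_t$.

{\bf Part 2.} We now bound the curvature. Cover $S$ by finitely many neighborhoods $I_i$ from \eqref{eq:ramp}, with vectors $v_i$, and take a subordinate partition of unity $\theta_i$. Define the vector field $v=\sum_i(\theta_i\circ\Pi)v_i$ on $\mathcal U$ and the function $u=T\cdot v$ on the moving curve. There is a $b>0$ such that $u\geq 3b$ at $t=0$ for all large $n$. By \eqref{eq:evol},
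	\[
	\heat u = k^2u-2\vec k\cdot Dv(T)-T\cdot D^2v(T,T) \geq k^2u-Ck-C.
	\]
The right side is at least $-C$ when $u\geq b$. After decreasing $\tau$, we get $u\geq 2b$ for $t\leq\tau$. At a spatial maximum of $h=k/(u-b)$, it follows that
	\[
	h_t \leq \frac{h}{u-b}\left(-bk^2+Ck+C\right) \leq -\frac{b^2}{2}h^3+Ch.
	\]
Hence $h^2\leq C/t$, and $k^2\leq C/t$. In particular, the flow of $\gamma_n$ exists on $[0,\tau]$, and each of its points moves by at most $C\sqrt t$.

{\bf Part 3.} Fix $t\in(0,\tau]$. The slices at time $t$ have uniform bounds on the curvature and its derivatives, and they lie within $o(1)$ of $\Gamma_t$. Their tangent lines therefore converge to those of $\Gamma_t$. For large $n$, the nearest point projection to $\Gamma_t$ is a covering map. It is homotopic to the identity of $S$, so it is a diffeomorphism. The slices are thus normal graphs over $\Gamma_t$ that tend to $0$ in $C^0$ and are bounded in every $C^r$. They converge smoothly.

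Finally, suppose that $\Gamma$ is embedded and that $p \neq q$ have the same image at a time $t\leq\tau$. By Part 2, $|\Gamma(p)-\Gamma(q)|\leq C\sqrt\tau+o(1)$. For small $\tau$ and large $n$, the points $p$ and $q$ then bound a short arc of $S$, whose image at time $t$ has small diameter. On this arc, $v$ is within $b$ of a constant vector $v_0$, so $T\cdot v_0\geq b$. The endpoints of the arc cannot have the same image.
\end{proof}


\section{Approximate solutions and the perturbation problem}
\label{sec:perturbation}

We fix a $(c,L)$-admissible chain. In this section, constants depend only on $c$, $d$, and the number of derivatives involved. All the estimates are pointwise, which is why $N$ plays no role. We set
	\[
	\eps(t)=e^{-c(L-2ct)}, \qquad \text{so that} \quad e^{-c\ell_j(t)}\leq\eps(t) \ \text{ for } t \leq 0.
	\]
Let $F(\cdot,t)$ be a parametrization of $\Sigma_t$ with normal velocity, and define the error $E$ by $F_t=\vec k+E$. Here $s$, $T$, and $\vec k$ refer to $\Sigma_t$.

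\begin{lemma}
\label{lem:error}
The fields $\vec k$ and $F_t$ are bounded together with all their derivatives. Moreover, $\int_{\Sigma_t}k\,ds\leq CN$ and $|E|\leq C\eps(t)$.
\end{lemma}

\begin{proof}
Where $\zeta_j\leq 1$ or $\zeta_{j+1}\leq 1$, the arc $W_j$ is part of a grim reaper and $E=0$. Elsewhere it is a graph over the $z$-axis, and $E$ is the normal component of
	\[
	\mathcal N[x]=x_t-\frac{x_{zz}}{1+|x_z|^2}.
	\]
The functions $y^0=-\phi_j(\zeta_j)e_j$ and $y^1=\phi_{j+1}(\zeta_{j+1})e_{j+1}$ satisfy $\mathcal N[y^0]=\mathcal N[y^1]=0$. Together with their derivatives, they are bounded by $Ce^{-c\zeta_j}$ and $Ce^{-c\zeta_{j+1}}$ respectively. This gives the first two assertions.

If $1\leq\zeta_j\leq2$, then $x-P_j-y^0$ and its derivatives are $O(e^{-c\ell_j(t)})$, and so is $\mathcal N[x]$. The case $1\leq\zeta_{j+1}\leq2$ is symmetric. In the remaining region $x=P_j+y^0+y^1$, and
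	\[
	|\mathcal N[x]|\leq C\left(|y^0_{zz}||y^1_z|+|y^1_{zz}||y^0_z|\right)\leq Ce^{-c(\zeta_j+\zeta_{j+1})}=Ce^{-c\ell_j(t)}. \qedhere
	\]
\end{proof}

The linearized equation has the potential $k^2$, which can exceed the rate $2c^2$ of $\eps(t)$. We compensate with a weight built from the vertical translations of the individual grim reapers.

\begin{lemma}
\label{lem:weight}
If $L$ is large, there is a smooth function $\omega$ on $\Sigma_t$, $t\leq 0$, such that
	\[
	c^2/2\leq\omega\leq 3, \qquad (\partial_t-\partial_s^2-k^2)\,\omega\geq -c^2\omega.
	\]
\end{lemma}

\begin{proof}
On $G_j(t)$, we have $e^{-c_j\zeta_j}=T\cdot e_j$ and $k=c_je^{-c_j\zeta_j}$. By \eqref{eq:evol}, the function $e^{-c_j\zeta_j}$ is in the kernel of $\partial_t-\partial_s^2-k^2$ on $G_j(t)$, and it is at least $k^2$. We define a smooth function $\psi$ on $\Sigma_t$ by
	\[
	\psi=\chi(\zeta_{j+1})e^{-c_j\zeta_j}+\chi(\zeta_j)e^{-c_{j+1}\zeta_{j+1}} \quad\text{on } W_j.
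	\]
On the two half arcs adjacent to the $j$th tip, $\Sigma_t$ and $\psi$ differ from $G_j(t)$ and $e^{-c_j\zeta_j}$ by $O(e^{-cL/2})$ in all derivatives. Therefore
	\[
	|(\partial_t-\partial_s^2-k^2)\psi|\leq Ce^{-cL/2}, \qquad k^2\leq\psi+Ce^{-cL/2}.
	\]
For $\omega=\psi+c^2/2$, we obtain $(\partial_t-\partial_s^2-k^2)\omega\geq-\frac{c^2}{2}\psi-Ce^{-cL/2}$, which is at least $-c^2\omega$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
{\bf Part 1.} We derive the equation for a normal graph $\gamma=F+V$ with $\|V\|_{C^2}$ small. The norms are those of $V$ as an $\R^d$-valued function of $s$, and $\nabla$ denotes the normal connection. We have
	\[
	\gamma_s=(1-V\cdot\vec k)T+\nabla_sV, \qquad (V_{ss})^\perp=\nabla_s^2V-(V\cdot\vec k)\vec k.
	\]
The curves $\gamma$ solve \eqref{eq:csf} up to reparametrization if and only if the vector
	\[
	Y=\gamma_t-|\gamma_s|^{-2}\gamma_{ss}=\vec k+E+V_t-|\gamma_s|^{-2}(\vec k+V_{ss})
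	\]
is parallel to $\gamma_s$, that is, $Y^\perp=(Y\cdot T)(1-V\cdot\vec k)^{-1}\nabla_sV$. Since $V_t\cdot T=-V\cdot T_t$, we have $|Y\cdot T|\leq C\|V\|_{C^2}$. Also, $|\gamma_s|^{-2}=1+2V\cdot\vec k+O(\|V\|_{C^1}^2)$. The equation is thus
	\begin{equation}
	\label{eq:graph}
	\nabla_tV=\nabla_s^2V+(V\cdot\vec k)\vec k-E+Q, \qquad |Q|\leq C\|V\|_{C^2}^2.
	\end{equation}

{\bf Part 2.} Fix $t_0<0$ and start the flow from $\Sigma_{t_0}$ at time $t_0$. Let $\eta>0$ be a small constant. Let $t_1\leq0$ be the largest time such that, on $[t_0,t_1)$, the flow exists and is a normal graph with $\|V\|_{C^2}\leq\eta$. The constants below are independent of $t_0$, $t_1$, and $\eta$.

On $[t_0,t_1)$, the curvature of $\gamma$ is bounded. So are all its derivatives, because they are bounded at $t_0$ by Lemma \ref{lem:error}. If $T_\gamma$ is the unit tangent vector of $\gamma$, then
	\[
	V_s=\frac{1-V\cdot\vec k}{T_\gamma\cdot T}\,T_\gamma-T,
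	\]
and repeated differentiation gives $\|V\|_{C^r}\leq C_r$ for every $r$. We view $V$ as a periodic function on $\R$ and apply the interpolation inequality, whose constant does not depend on the period:
	\begin{equation}
	\label{eq:interp}
	\|V\|_{C^2}\leq C\|V\|_{C^0}^{3/4}\|V\|_{C^8}^{1/4}\leq C\|V\|_{C^0}^{3/4}.
	\end{equation}
In particular, $|Q|\leq C\eta^{2/3}\|V\|_{C^2}^{4/3}\leq C\eta^{2/3}\|V\|_{C^0}$.

Where $V\neq0$, equation \eqref{eq:graph} implies $(\partial_t-\partial_s^2-k^2)|V|\leq|E|+|Q|$. Let $m(t)$ be the maximum of $|V|/\omega$ on $\Sigma_t$. At a point where a positive maximum is attained, $|V|_{ss}\leq m\,\omega_{ss}$. By Lemmas \ref{lem:error} and \ref{lem:weight}, the locally Lipschitz function $m$ satisfies, almost everywhere,
	\[
	m'\leq (c^2+C\eta^{2/3})\,m+C\eps(t).
	\]
We fix $\eta$ so that $C\eta^{2/3}\leq c^2/2$. Since $m(t_0)=0$ and $\eps'=2c^2\eps$, integration gives $m(t)\leq C\eps(t)$. By \eqref{eq:interp},
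	\begin{equation}
	\label{eq:final}
	\|V(\cdot,t)\|_{C^2}\leq C\eps(t)^{3/4}\leq Ce^{-3cL/4}.
	\end{equation}
We choose $L_0$ so that the right side is at most $\eta/2$. The flow then extends to $t_1$, and beyond it with $\|V\|_{C^2}<\eta$ if $t_1<0$. Hence $t_1=0$, and \eqref{eq:final} holds on $[t_0,0]$.

{\bf Part 3.} Let $t_0\to-\infty$. The fields $V$ have uniformly bounded derivatives in $s$, and by the equation also in $t$. A subsequence converges smoothly on compact time intervals to a solution of \eqref{eq:graph} on $(-\infty,0]$ that satisfies \eqref{eq:final}. After reparametrization, $F+V$ is an ancient solution of \eqref{eq:csf}. Its curvature is at most $k+C\eps(t)^{3/4}$, hence bounded. The length of $\Sigma_t$ grows linearly in $|t|$ while $\eps(t)$ decays exponentially, so Lemma \ref{lem:error} shows that the total curvature is bounded as well.
\end{proof}

\end{document}
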